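\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\bE{\mathbf E}\def\bP{\mathbf P}
\def\Ac{\mathcal A}\def\Lc{\mathcal L}\def\Dc{\mathcal D}\def\Ec{\mathcal E}\def\Nc{\mathcal N}
\def\lin{\mathsf a}\def\eps{\varepsilon}
\DeclareMathOperator{\Exc}{Exc}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Var}{Var}

\title{Fully nonlinear stochastic PDEs with space--time white noise:\\ renormalization and the Edwards--Wilkinson limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

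\begin{abstract}
We determine the limit of the monotone finite difference regularizations of $du=F(D^2u)\,dt+dW$, where $F$ is a uniformly elliptic Bellman or Isaacs operator and $\dot W$ is space--time white noise. The dimension is arbitrary, and $F$ need not be convex or close to linear. After subtraction of a divergent function of time, the solutions converge in law to the solution of a linear stochastic heat equation. The limit is driven by the original noise and by a second, independent white noise, which is present exactly when $F$ is not affine. In that case the regularizations have no pathwise limit. The proof rests on a local limit theorem for the linearized equation, whose coefficients are generated by the solution itself.
\end{abstract}

\section{Introduction}

We consider the fully nonlinear stochastic partial differential equation (SPDE)
\begin{equation}\label{spde}
du=F(D^2u)\,dt+dW\quad\text{in }(0,\infty)\times\R^d,\qquad u(0,\cdot)=u_0,
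\end{equation}
where $F$ is uniformly elliptic and $\dot W$ is white in time and in space. The model case is the generator of volatility uncertainty, $F(M)=\frac12\sup_{a\in\Sigma}\Tr[aM]$. Suppose for a moment that $W$ consists of finitely many Brownian motions with smooth coefficients. After time reversal, \eqref{spde} is then one of the equations that Matoussi, Possama\"i and Sabbagh \cite{MPS} represent by second order backward doubly stochastic differential equations (2BDSDEs). Its solution is a supremum, over volatilities, of solutions of linear equations. We ask what becomes of this solution when the noise is white in space. There are three obstacles.
\begin{itemize}
\item[(i)] The expected regularity of $u$ is $1-d/2$. Hence $D^2u$ is as rough as the noise, and $F(D^2u)$ has no meaning.
\item[(ii)] For homogeneous $F$ the equation is scale invariant, so there is no scale at which the nonlinearity is a small perturbation.
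\item[(iii)] There is in general no divergence structure, and no invariant measure is known explicitly.
\end{itemize}

\paragraph{Literature review for fully nonlinear SPDEs.}
Stochastic viscosity solutions go back to Lions and Souganidis \cite{LS}. They were developed further in \cite{BM,MPS,BKMZ}, and \cite{Sou} is a survey. Seeger \cite{See} proved convergence of monotone schemes for them. These works treat noise that is regular in space. Spatially rough noise is the subject of the theory of singular SPDEs \cite{Hai}, which includes quasilinear equations \cite{OW,GH}. That theory requires subcriticality, which fails here by (ii).

\paragraph{Literature review for fluctuation limits.}
The additive stochastic heat equation, or Edwards--Wilkinson equation, describes the fluctuations of the Ginzburg--Landau interface \cite{NS,GOS}. That model is reversible and in divergence form. For nonlinear divergence form SPDEs, a law of large numbers is proved in \cite{CDS}. For a class of monotone growth models with Gaussian noise, Chatterjee \cite{Cha} proved that the variance is sublinear in time. In the homogenization of fully nonlinear equations, the algebraic error bounds of \cite{AS,LiS} do not reach the scale of the fluctuations. The sharper results \cite{AL,DG} concern linear operators in a prescribed environment. We know of no earlier identification of the fluctuation limit for an equation such as \eqref{spde}.

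\paragraph{Main contributions.}
We regularize \eqref{spde} by a monotone finite difference scheme. Theorem \ref{main} states that the recentred solutions converge in law to the solution of
\begin{equation}\label{limit}
dU=\Tr[\bar M D^2U]\,dt+dW+\sqrt{\bar\sigma^2-1}\;dW',\qquad U(0,\cdot)=u_0,
\end{equation}
where $W'$ is an independent copy of $W$. It also states that $\bar\sigma>1$ for \emph{every} non-affine $F$. Thus white noise replaces the whole family of volatilities by a single one, and the limit is not a function of the driving noise.

As in \cite{NS,GOS,Cha}, the derivative of the solution with respect to the noise is the transition kernel of a random walk. The environment of this walk is $DF$ evaluated at the discrete Hessian of the solution. The difficulty is to bound the total mass of this kernel in $L^2$. Uniform ellipticity gives no such bound in general, and no mixing property of the environment is available at the outset. We proceed in three steps. First, a qualitative homogenization argument shows that a large cylinder is good with high probability, through an event that involves only the noise in one time window. Second, these events are essentially independent across scales, which yields regularity estimates that are optimal up to an arbitrarily small power. Third, these estimates allow us to use difference quotients of the nonlinear equation as correctors. This gives an algebraic rate, which removes the loss.

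Several tools are borrowed. The effective coefficients are constructed as in \cite{PV,Law}. The large-scale regularity follows the compactness method of \cite{AvL}; see also \cite{AS}. The comparison of linearized and nonlinear correctors is inspired by the divergence form theory of \cite{AFK}. The Hessian estimate adapts \cite{Ev,Lin}, and the last step uses the integration by parts formula of \cite{NP}.

\paragraph{Structure of the paper.}
Section \ref{s2} contains the assumptions, the main theorem and the linear estimates. Section \ref{s3} constructs the effective operator. Section \ref{s4} proves the regularity estimates and the rate, and Section \ref{s5} the local limit theorem. Section \ref{s6} proves the main theorem. Three deterministic lemmas are proved in the Appendix.

\paragraph{Notations.}
Points of $\Z\times\Z^d$ are written $z=(n,x)$. For an integer $L\ge1$, the cylinder of radius $L$ is
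\[
Q_L(z)=z+\{(n,x):-L^2<n\le0,\ |x|_\infty\le L\},\qquad Q_L=Q_L(0).
\]
The \emph{bottom time} of $Q_L(n,x)$ is $n-L^2$. The average of $f$ over $Q$ is $\langle f\rangle_Q$, and $\|\cdot\|_p$ is the norm of $L^p(\P)$. The constants $C,c>0$ may change from line to line. They depend on $d$, $F$, the stencil and the parameters declared fixed, but never on a scale or on a starting time. Events indexed by $L$ hold \emph{with overwhelming probability} (w.o.p.) if, for every $p$, they fail with probability at most $C_pL^{-p}$, uniformly in the starting times and tilts that appear.

\section{Preliminaries and assumptions}\label{s2}

\subsection{The non-linearity}

Let $\Lambda\subset\Z^d\setminus\{0\}$ be a finite set that contains the canonical basis and no pair $\{\ell,-\ell\}$. Fix $\lambda>0$ and set
\[
\Ac=\Big\{a\in\R^\Lambda:\ a_\ell\ge\lambda\ \text{for all }\ell,\quad 2\sum_\ell a_\ell\le1-\lambda\Big\}.
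\]
We regard $F$ as a function of the directional derivatives $(\partial_\ell^2u)_{\ell\in\Lambda}$. Let $\omega_r(q)$ be the diameter of the essential range of $DF$ on the open ball $B_r(q)\subset\R^\Lambda$.

\begin{Assumption}\label{ass}
The function $F:\R^\Lambda\to\R$ is Lipschitz, and
\begin{itemize}
\item[\rm(i)] $DF\in\Ac$ almost everywhere;
\item[\rm(ii)] $\sup_q\int_{B_1(q)}\omega_r\le Cr$ for $0<r\le1$.
\end{itemize}
\end{Assumption}

\begin{Remark}
Condition (i) is uniform ellipticity together with the CFL condition, and the latter only fixes the unit of time. Condition (ii) holds if $DF$ is Lipschitz, and if $F$ is a min--max of finitely many affine functions. It also holds if $F$ is convex, because then $\omega_r(q)\le Cr^{1-|\Lambda|}\Delta F(B_{3r}(q))$. By \cite{MW}, all matrices in a compact set of positive definite matrices can be written as $\sum_\ell a_\ell\ell\ell^\top$, with one finite set $\Lambda$ and with weights bounded above and below. So we cover every uniformly elliptic operator $\sup_{a\in\Sigma}\Tr[aM]$, and every such Isaacs operator with finitely many controls. The ellipticity ratio is arbitrary.
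\end{Remark}

Let $F_k$ be the mollification of $F$ at scale $1/k$. Let $\lin(q,q')$ be a Borel choice of a cluster point of $\int_0^1DF_k(q+t(q'-q))\,dt$. Then $\lin(q,q')\in\Ac$, we have $\lin(q,q)=DF(q)$ for almost every $q$, and
\begin{equation}\label{mv}
F(q')-F(q)=\lin(q,q')\cdot(q'-q),\qquad |\lin(q',q'')-\lin(q,q)|\le\omega_r(q)\ \text{ if }q',q''\in B_r(q).
\end{equation}

\subsection{The regularized equation and the main result}

For $t\in N^{-2}\Z_+$ and $x\in N^{-1}\Z^d$, define $u^N(0,x)=u_0(x)$ and
\begin{equation}\label{scheme}
u^N(t+N^{-2},x)=u^N(t,x)+N^{-2}F^N\big(\nabla_N^2u^N(t,x)\big)+N^dW\big((t,t+N^{-2}]\times(x+[0,N^{-1})^d)\big).
\end{equation}
Here $\nabla^2_Nf(x)=\big(N^2[f(x+\ell/N)+f(x-\ell/N)-2f(x)]\big)_{\ell\in\Lambda}$ and $F^N(q)=N^{1+d/2}F(N^{-1-d/2}q)$. For positively homogeneous $F$, such as the operators above, $F^N=F$ and \eqref{scheme} is the standard explicit scheme for \eqref{spde}. We extend $u^N$ as a piecewise constant function.

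On the unit lattice we write
\[
\partial v(n,x)=v(n,x)-v(n-1,x),\qquad H_\ell v(n,x)=v(n-1,x+\ell)+v(n-1,x-\ell)-2v(n-1,x).
\]
The function $u(n,x)=N^{1-d/2}u^N(n/N^2,x/N)$ then solves
\begin{equation}\label{micro}
\partial u=F(Hu)+\xi,
\end{equation}
where the $\xi(z)$ are independent standard Gaussian variables. We take them to be defined for all $z\in\Z^{1+d}$. For a random variable $f=f(\xi)$ we write $f(z)=f(\xi(z+\cdot))$.

A \emph{solution with tilt} $A\in\R^\Lambda$ is a solution of $\partial u=F(Hu+A)+\xi$. We denote by $u^{s,A}$ the one that vanishes at time $s$, and we put $u^s=u^{s,0}$. To avoid confusion with \eqref{scheme}, the superscript $N$ is never used as a starting time. The renormalization is
\[
c_N(t)=N^{d/2-1}\,\E\,u^0(\lfloor N^2t\rfloor,0).
\]
It does not depend on $u_0$, and $N^{-1-d/2}c_N(t)$ converges to a multiple of $t$ by Lemma \ref{conc} below.

\begin{Theorem}\label{main}
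Let Assumption \ref{ass} hold and let $d\ge1$. There exist $\bar a\in\Ac$ and $\bar\sigma\ge1$ with the following properties. Let $u_0$ be bounded and uniformly continuous, and let $U$ solve \eqref{limit} with $\bar M=\sum_\ell\bar a_\ell\ell\ell^\top$.
\begin{itemize}
\item[\rm(i)] For finitely many $t_i>0$, $\varphi_i\in C_c^\infty(\R^d)$ and $g_j\in L^2(\R_+\times\R^d)$,
\[
\Big(\int\big(u^N(t_i,x)-c_N(t_i)\big)\varphi_i(x)\,dx,\ W(g_j)\Big)_{i,j}\ \Longrightarrow\ \Big(\langle U(t_i),\varphi_i\rangle,\ W(g_j)\Big)_{i,j}.
\]
If $d=1$, the $\varphi_i$ may also be Dirac masses.
\item[\rm(ii)] We have $\bar\sigma=1$ if and only if $F$ is affine. Otherwise, for $t>0$ and $\varphi\ne0$, no subsequence of $\int(u^N(t,x)-c_N(t))\varphi(x)\,dx$ converges in probability.
\item[\rm(iii)] For all $n\ge1$, we have $c\sum_{k=1}^nk^{-d/2}\le\Var u^0(n,0)\le C\sum_{k=1}^nk^{-d/2}$.
\end{itemize}
\end{Theorem}

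Formulas for $\bar a$ and $\bar\sigma$ are given in \eqref{formulas}. The theorem concerns the regularization \eqref{scheme} and finite-dimensional distributions. We do not treat continuum mollifications of the noise or degenerate $F$.

\subsection{Connection with random walks}

An \emph{environment} is a map $b:\Z^{1+d}\to\Ac$. We set $\Lc_b=\partial-b\cdot H$. Under $\bP_z^b$, the walk $Z_k=(n-k,X_k)$ starts at $z=(n,x)$ and moves backward in time. From a point $z'$ it makes each spatial step $\pm\ell$ with probability $b_\ell(z')$, and the step $0$ otherwise. For bounded stopping times $\sigma$,
\begin{equation}\label{dynkin}
v(z)=\bE^b_z\Big[v(Z_\sigma)+\sum_{k<\sigma}\Lc_bv(Z_k)\Big].
\end{equation}
The process $X$ is a martingale with bounded steps, so
\begin{equation}\label{azuma}
\bP^b_z\Big(\max_{k\le n}|X_k-X_0|>r\Big)\le Ce^{-cr^2/n}.
\end{equation}
Let $\tau_Q$ be the exit time from $Q$, and let $\bar Q$ be $Q$ together with the points reachable from $Q$ in one step. If $u$ and $u'$ are solutions with tilts $A$ and $A'$, then \eqref{mv} gives
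\begin{equation}\label{diff}
\Lc_b(u'-u)=b\cdot(A'-A),\qquad b=\lin(Hu+A,Hu'+A').
\end{equation}
We write $a^s=\lin(Hu^s,Hu^s)$.

We use the discrete Krylov--Safonov theory of Kuo and Trudinger \cite{KT1,KT2} in the following form. The constants depend only on $d,\Lambda,\lambda$, and in (iii) on $K$.

\begin{Lemma}\label{KT}
Let $b$ be any environment.
\begin{itemize}
\item[\rm(i)] For $z\in Q=Q_L$, we have $\bE_z^b\sum_{k<\tau_Q}|f(Z_k)|\le CL^2\langle|f|^{d+1}\rangle_Q^{1/(d+1)}$.
\item[\rm(ii)] There is $\alpha\in(0,1)$ such that, if $\Lc_bv=0$ in $Q_L$, then for $(n,x),(n',x')\in Q_{\lfloor L/2\rfloor}$,
\[
|v(n,x)-v(n',x')|\le C\Big(\frac{|n-n'|^{1/2}+|x-x'|}{L}\Big)^\alpha\sup_{\bar Q_L}|v|.
\]
\item[\rm(iii)] Let $1\le r\le L$, $L^2/K\le n\le KL^2$, and let $y\in\Z^d$ satisfy $|y|_\infty\le KL$ and $|y|_1\le n$. With probability at least $c(r/L)^C$, we have $|X_n-X_0-y|_\infty<r$ and $\max_{k\le n}|X_k-X_0|_\infty\le|y|_\infty+L$.
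\end{itemize}
\end{Lemma}

Statement (i) is their maximum principle and (ii) is their H\"older estimate. Statement (iii) is their Harnack inequality applied along a chain of $C\log(2L/r)$ cylinders; at bounded scales one follows a single path. The Appendix derives the following discrete $W^{2,\eps}$ estimate from them.

\begin{Lemma}\label{hess}
There is $\gamma>0$ with the following property. If $|v|\le\kappa L^2$ on $\bar Q_L$ and $|\Lc_bv|\le\kappa$ on $Q_L$, then for all $M\ge1$,
\[
|\{z\in Q_L:|Hv(z)|>M\kappa\}|\le CM^{-\gamma}|Q_L|.
\]
\end{Lemma}

Affine functions of $x$ are annihilated by every $\Lc_b$. We measure the distance to them by the \emph{excess}
\[
\Exc(v,L)=L^{-2}\min_{p\in\R^d,\,e\in\R}\ \max_{(n,x)\in\bar Q_L}|v(n,x)-p\cdot x-e|.
\]

\section{A priori estimates and the effective operator}\label{s3}

\subsection{Concentration and local equilibrium}

\begin{Lemma}\label{conc}
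For $|A|\le1$ there is a number $\bar F(A)$ such that $|\bar F(A)-\bar F(0)|\le|A|$ and
\[
|\E u^{0,A}(n,0)-n\bar F(A)|\le C\sqrt{n\log(2n)}.
\]
For fixed $M\ge1$, w.o.p.,
\begin{equation}\label{conc1}
|u^{s,A}(n,x)-(n-s)\bar F(A)|\le\tfrac12L^{3/2}\quad\text{for all }(n,x)\in\bar Q_L\text{ and }-ML^2\le s\le-L^2.
\end{equation}
In particular, w.o.p.,
\begin{equation}\label{conc2}
\Exc(u^s-u^{s'},L)\le L^{-1/2}\quad\text{for all }s,s'\in[-ML^2,-L^2].
\end{equation}
\end{Lemma}

\begin{proof}
The difference $v$ of two solutions with noises $\xi$ and $\xi'$ solves $\Lc_bv=\xi-\xi'$ for some $b$. By \eqref{dynkin}, $u^{0,A}(n,x)$ is therefore a $\sqrt n$-Lipschitz function of $\xi\in\ell^2$. Its mean $\mu_n$ does not depend on $x$, and Gaussian concentration gives
\[
\P\big(|u^{0,A}(n,x)-\mu_n|>r\sqrt n\big)\le2e^{-r^2/2}.
\]
By \eqref{diff}, $u^{0,A}(n+m,0)-u^{n,A}(n+m,0)$ is a convex combination of the values $u^{0,A}(n,x)$ with $|x|\le Cm$. Hence
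\[
|\mu_{n+m}-\mu_n-\mu_m|\le C\sqrt{n\log(2m)}.
\]
Taking $m=n$, we see that $\lim_k2^{-k}\mu_{2^kn}$ exists and lies within $C\sqrt{n\log(2n)}$ of $\mu_n$. By the same inequality this limit is additive in $n$, so it equals $n\bar F(A)$ for some $\bar F(A)$. The Lipschitz bound follows from \eqref{diff}, and \eqref{conc1} follows from a union bound.
\end{proof}

\begin{Lemma}\label{stat}
There are integers $n_k\to\infty$ such that $Hu^{-n_k}(0)$ converges in probability to a random vector $h$. Moreover,
\[
L^{-2}\sum_{n=1}^{L^2}\E\big[|Hu^{-n}(0)-h|\wedge1\big]\le CL^{-c},\qquad \E\,\omega_r(h)\le Cr.
\]
\end{Lemma}

\begin{proof}
Put $\varrho(n,m)=\E[|Hu^{-n}(0)-Hu^{-m}(0)|\wedge1]$. For $0\le j\le L^2$, apply Lemma \ref{hess} to $u^{-L^2-j}-u^{-L^2}-j\bar F(0)$. By \eqref{conc1} we may take $\kappa=L^{-1/2}$ w.o.p., and we choose $M=L^{1/4}$. Stationarity of the noise gives $L^{-2}\sum_{n\le L^2}\varrho(n,n+j)\le CL^{-c}$. Hence the average of $\varrho(n,m)$ over $n,m\le L^2$ is at most $CL^{-c}$.

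We can therefore choose $n_k\in(4^{k-1},4^k]$ such that the average of $\varrho(n_k,m)$ over $m\le4^k$ is at most $C2^{-ck}$. The triangle inequality, averaged over $m\le4^k$, gives $\varrho(n_k,n_{k+1})\le C2^{-ck}$. This proves the convergence and the first estimate.

For $n\ge2$, the vector $Hu^{-n}(0)$ is the sum of the nondegenerate Gaussian vector $H\xi(0)$ and an independent vector. Assumption \ref{ass}(ii) gives $\E\,\omega_r(Hu^{-n}(0))\le Cr$. Since $\omega_r$ is lower semicontinuous, this bound passes to the limit.
\end{proof}

We set $a^\infty(z)=\lin(h(z),h(z))$. This environment is stationary and ergodic, being a function of the shifted noise.

\subsection{The effective coefficients}

For a random variable $f$, let $\Pi f=\bE_0^{a^\infty}f(Z_1)$. Then $\Lc_{a^\infty}f=f-\Pi f$ as stationary fields.

\begin{Lemma}\label{corr}
There is $\bar a\in\Ac$ with the following property. For every $\eps>0$ there is a bounded $\R^\Lambda$-valued random variable $\chi$ such that $\chi-\Pi\chi=a^\infty-\bar a+r$ with $\|r\|_{d+1}\le\eps$.
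\end{Lemma}

\begin{proof}
The annihilator of $(I-\Pi)L^\infty\subset L^{d+1}$ consists of the $f\in L^{(d+1)/d}$ with $\Pi^*f=f$. The operator $\Pi^*$ is positive and preserves expectations. For such an $f$ we have $\Pi^*f^+\ge f^+$, and hence $\Pi^*f^+=f^+$. Every step has probability at least $\lambda$, and the space--time steps generate $\Z^{1+d}$. So the event $\{f^+>0\}$ is shift invariant, and it has probability $0$ or $1$.

Thus every element of the annihilator has a sign, and the annihilator has dimension at most one. If it is spanned by a probability density $f$, set $\bar a=\E[fa^\infty]$. If it is trivial, take any $\bar a\in\Ac$. In both cases the Hahn--Banach theorem applies.
\end{proof}

Let $\bar\Lc=\partial_t-\Tr[\bar MD^2]$. Let $\bar P_t$ be its semigroup and $\bar p(t,x)$ its kernel. For a cylinder $Q$ of radius $L$, define the \emph{defect}
\[
\Dc(b,Q)=L^{-2}\max_{z\in Q}\Big|\bE_z^b\sum_{k<\tau_Q}(b-\bar a)(Z_k)\Big|\le C.
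\]
Let $\|\phi\|_{3,L}$ be the $C^3$ norm of $(t,x)\mapsto\phi(L^2t,Lx)$, taken over the times from the bottom time of $Q$ onwards. The next two lemmas are proved in the Appendix.

\begin{Lemma}\label{twoscale}
Let $\phi$ be smooth and put $\Theta=\|\phi\|_{3,L}\big(\Dc(b,Q)^{1/3}+L^{-1}\big)$.
\begin{itemize}
\item[\rm(i)] For $z\in Q$ and any stopping time $\sigma\le\tau_Q$,
\[
\Big|\phi(z)-\bE^b_z\Big[\phi(Z_\sigma)+\sum_{k<\sigma}\bar\Lc\phi(Z_k)\Big]\Big|\le C\Theta.
\]
\item[\rm(ii)] Suppose that $\bar\Lc\phi=0$ and that $Q$ has bottom time $n$. If $(n',x)\in Q$ is within distance $L/2$ of the axis of $Q$, then
\[
\big|\phi(n',x)-\bE^b_{(n',x)}\phi(Z_{n'-n})\big|\le C\Theta+C\|\phi\|_\infty e^{-cL^2/(n'-n)}.
\]
\end{itemize}
\end{Lemma}

\begin{Lemma}\label{decay}
For every $\delta>0$ there are $\eps>0$, $L_0$ and $\theta\in(0,1/8)$, with $1/\theta$ an integer, such that the following holds. If $L\ge L_0$ is a multiple of $1/\theta$ and $\Dc(b,Q_L)\le\eps$, then every $v$ satisfies
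\[
\Exc(v,\theta L)\le\theta^{-\delta}\Exc(v,L)+\theta^{-2}\max_{Q_L}|\Lc_bv|.
\]
\end{Lemma}

For arbitrary $b$ we shall use the trivial bound $\Exc(v,\theta L)\le\theta^{-2}\Exc(v,L)$.

\subsection{Good cylinders}

A solution $u$ with tilt $A$ is called \emph{$\eta$-flat} in $Q_L$ if
\[
|A|+\Exc(u-u^{-L^2},L)\le\eta.
\]
Flatness in other cylinders is defined by translation. The point of the next result is that the good event depends neither on the solutions nor on the noise outside one time window.

\begin{Proposition}\label{good}
For every $\eps>0$ there are $\eta>0$ and events $\Ec_L$ such that:
\begin{itemize}
\item[\rm(i)] $\Ec_L$ depends only on the noise at times in $(-L^2,-\eta L^2]$, and $\P(\Ec_L)\to1$;
\item[\rm(ii)] on $\Ec_L$, any two $\eta$-flat solutions $u,u'$ with tilts $A,A'$ satisfy $\Dc(\lin(Hu+A,Hu'+A'),Q_L)\le\eps$.
\end{itemize}
Moreover, $\Dc(a^\infty,Q_L)\to0$ in probability.
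\end{Proposition}

\begin{proof}
It suffices to obtain the bound $C_1\eps$ in (ii), with $C_1$ independent of $\eps$. Write $Q=Q_L$, $Q'=Q\cap\{n\le-\eps L^2\}$ and $\hat u=u^{-L^2}$.

\emph{Step 1.} Take $\chi$ and $r$ from Lemma \ref{corr}. For any environment $b$,
\[
|\Lc_b\chi-(b-\bar a)|\le|r|+C_\chi|b-a^\infty|.
\]
The walk spends at most $\eps L^2+1$ steps in $Q\setminus Q'$. Apply \eqref{dynkin} to $\chi$ after these steps and use Lemma \ref{KT}(i). This gives
\[
\Dc(b,Q)\le C\eps+C_\chi L^{-2}+C\langle|r|^{d+1}\rangle_Q^{\frac1{d+1}}+C_\chi\langle|b-a^\infty|\mathbf 1_{Q'}\rangle_Q^{\frac1{d+1}}.
\]
By the ergodic theorem, the third term is at most $C\eps$ with probability tending to one. Taking $b=a^\infty$ proves the last assertion of the proposition.

By Lemma \ref{stat} and \eqref{mv}, $\langle|a^{-L^2}-a^\infty|\rangle_Q\to0$ in probability. Hence, for some $\eta_1>0$, the event
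\[
\Ec_L^1=\big\{\text{every $b$ with }\langle|b-a^{-L^2}|\mathbf 1_{Q'}\rangle_Q<\eta_1\text{ satisfies }\Dc(b,Q)\le C_1\eps\big\}
\]
has probability tending to one.

\emph{Step 2.} We have $\omega_{\eta_2}(H\hat u)\le\omega_{2\eta_2}(h)+C\mathbf 1_{\{|H\hat u-h|\ge\eta_2\}}$. By Lemma \ref{stat} and the ergodic theorem, for small $\eta_2>0$ the event
\[
\Ec^2_L=\big\{\langle\omega_{\eta_2}(H\hat u)\mathbf 1_{Q'}\rangle_Q<\eta_1/2\big\}
\]
also has probability tending to one. Let $\Ec_L=\Ec_L^1\cap\Ec_L^2$. This event is determined by $H\hat u$ on $Q'$, so (i) holds whenever $\eta\le\eps$.

\emph{Step 3.} Let $u$ be $\eta$-flat. Apply Lemma \ref{hess} to $u-\hat u$ minus an affine function, using \eqref{diff}. We obtain $|Hu+A-H\hat u|<\eta_2$ outside a fraction $C(\eta/\eta_2)^\gamma$ of $Q$. The same holds for $u'$. By \eqref{mv}, on $\Ec_L^2$ the environment $b=\lin(Hu+A,Hu'+A')$ satisfies
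\[
\langle|b-a^{-L^2}|\mathbf 1_{Q'}\rangle_Q<\eta_1/2+C(\eta/\eta_2)^\gamma.
\]
For small $\eta$ this is less than $\eta_1$, and (ii) follows from $\Ec^1_L$.
\end{proof}

\section{Regularity and rate of homogenization}\label{s4}

We first record a counting estimate. Let $\beta_k\in\{0,1\}$ be random variables with $\E\beta_k\to0$. Suppose that, for some $m$, the variables in each residue class of indices modulo $m$ are independent. H\"older's inequality gives, for every $t>0$,
\[
\E e^{t\sum_{i\le k}\beta_i}\le\prod_{i\le k}(1+e^{mt}\E\beta_i)^{1/m}\le C_t2^k.
\]
Therefore, for all $\delta,p>0$,
\begin{equation}\label{count}
\P\Big(\sum_{i\le k}\beta_i>\delta k\Big)\le C_{\delta,p}\,e^{-pk}.
\end{equation}

\subsection{Regularity of differences of solutions}

\begin{Proposition}\label{reg}
Let $s\le-L^2$ and fix $\delta>0$. The following hold w.o.p.
\begin{itemize}
\item[\rm(i)] $\Exc(u^s-u^{-L^2},L)\le L^{-1/4}$.
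\item[\rm(ii)] Let $u'$ be any solution in $Q_L$, with tilt $A$, such that $\kappa:=|A|+\Exc(u'-u^s,L)\le L^{-1/5}$. Then $|H(u'-u^s)(0)|\le L^\delta\kappa$.
\end{itemize}
\end{Proposition}

\begin{proof}
We may assume $\delta\le1/20$. Take $\theta,\eps$ from Lemma \ref{decay}, and then $\eta,\Ec_L$ from Proposition \ref{good}. Put $L_k=\theta^{-k}$ and $\beta_k=\mathbf 1_{\Ec_{L_k}^c}$. The time windows of $\beta_k$ and $\beta_{k'}$ are disjoint once $|k-k'|$ exceeds a constant. So \eqref{count} applies.

\emph{Step 1: proof of} (i). Write $u_k=u^{-L_k^2}$ and $e_k=\Exc(u^s-u_k,L_k)$. Let $K$ satisfy $L_K^2\le-s<L_{K+1}^2$, and let $j\le K$ be large. With overwhelming probability at scale $L_j$, two things hold for all $k\ge j$: we have $\sum_{i\le k}\beta_i\le\delta k$, and \eqref{conc2} holds at scale $L_k$ with $M=\theta^{-2}$. We work on this event, where $e_K\le L_K^{-1/2}$.

Suppose that $j<k\le K$ and $e_k\le\eta$. Then $u^s$ and $u_k$ are both $\eta$-flat in $Q_{L_k}$. If $\beta_k=0$, Lemma \ref{decay} applies to their difference. Otherwise we use the trivial bound. Together with \eqref{conc2} for $u_k-u_{k-1}$, this gives
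\[
e_{k-1}\le\theta^{-\delta-2\beta_k}e_k+L_{k-1}^{-1/2}.
\]
A downward induction now yields, for $j\le i\le K$,
\[
e_i\le\sum_{k\ge i}L_k^{-1/2+3\delta}\le CL_i^{-1/3}\le\eta.
\]
For general $L$, choose $j$ with $L_{j-1}<L\le L_j$. If $s\le-L_j^2$, combine the bound on $e_j$ with \eqref{conc2} for $u_j-u^{-L^2}$. If $s>-L_j^2$, then \eqref{conc2} suffices. This proves (i).

\emph{Step 2: proof of} (ii). Now let $L_K\le L<L_{K+1}$ and $k_0=\lceil\delta K\rceil$. By (i) and \eqref{count}, w.o.p. we have $\sum_{i\le K}\beta_i\le\delta K$ and $e_k\le\eta/2$ for all $k_0\le k\le K$. Put
\[
x_k=|A|+\Exc(u'-u^s,L_k),\qquad\text{so that }x_K\le\theta^{-2}\kappa.
\]
As long as $x_k\le\eta/2$, both solutions are $\eta$-flat in $Q_{L_k}$. Then \eqref{diff} and Lemma \ref{decay} give
\[
x_{k-1}\le\theta^{-\delta-2\beta_k}x_k+\theta^{-2}|A|.
\]
By induction, $x_k\le C(K+1)L^{3\delta}\kappa\le\eta/2$ for all $k_0\le k\le K$ when $L$ is large. Finally,
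\[
|H(u'-u^s)(0)|\le CL_{k_0}^2x_{k_0}\le L^{6\delta}\kappa.
\]
Since $\delta$ is arbitrary, (ii) follows.
\end{proof}

Apply (ii) with $u'=u^{-L^2}$, using (i), first for a given $s$ and then for $s=-n_k\to-\infty$. We obtain, for $s\le-L^2$,
\begin{equation}\label{loceq}
|Hu^s(0)-h(0)|\le L^{-1/5}\quad\text{w.o.p.}
\end{equation}
By \eqref{mv} and Lemma \ref{stat}, it follows that
\begin{equation}\label{loceq2}
\E|a^s(n,x)-a^\infty(n,x)|\le C(n-s)^{-1/10}\qquad(n>s).
\end{equation}

\subsection{An algebraic rate}

\begin{Proposition}\label{rate}
For all $s\le-L^2$, we have $\E\,\Dc(a^s,Q_L)\le CL^{-c}$.
\end{Proposition}

\begin{proof}
For $\alpha\in\R^\Lambda$, let $\Dc_\alpha$ be the defect defined with $\alpha$ in place of $\bar a$. Let $a$ be either $a^s$ or $a^\infty$.

\emph{Step 1: a corrector from the nonlinear equation.} Fix $\ell\in\Lambda$. Let $s_0=-2L^2$, and let $A$ be $L^{-1/4}$ times the $\ell$-th basis vector of $\R^\Lambda$. Define
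\[
\alpha^L_\ell=L^{1/4}\big(\bar F(A)-\bar F(0)\big),\qquad \chi(n,x)=L^{1/4}\big(u^{s_0,A}-u^{s_0}\big)(n,x)-(n-s_0)\alpha_\ell^L.
\]
By \eqref{diff},
\[
\Lc_b\chi=b_\ell-\alpha^L_\ell,\qquad b=\lin(Hu^{s_0},Hu^{s_0,A}+A).
\]
By \eqref{conc1}, w.o.p. $|\chi|\le L^{7/4}$ on $\bar Q_L$. Also $|u^{s_0,A}-u^{s_0}|\le2L^2|A|$ up to time $0$. So Proposition \ref{reg}(ii) applies around every point of $Q_L$, and w.o.p. $|H\chi|\le3L^\delta$ on $Q_L$.

Take $\delta\le1/20$. By \eqref{loceq}, both arguments of $b$ are then w.o.p. within $CL^{-1/5}$ of $h$ on $Q_L$. With \eqref{mv}, Lemma \ref{stat} and \eqref{loceq2}, this gives
\[
\E\langle|a-b|\rangle_{Q_L}\le CL^{-1/5}.
\]
Moreover, w.o.p. $|\Lc_a\chi-(a_\ell-\alpha_\ell^L)|\le CL^\delta|a-b|$ on $Q_L$. Now use \eqref{dynkin} and Lemma \ref{KT}(i), for each $\ell$. For small $\delta$ we get
\[
\E\,\Dc_{\alpha^L}(a,Q_L)\le CL^{-1/4}+CL^{\delta-\frac1{5(d+1)}}\le CL^{-c}.
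\]

\emph{Step 2: identification of $\alpha^L$.} By \eqref{azuma}, $\bE_0^a\tau_{Q_L}\ge cL^2$. Hence
\[
|\alpha-\alpha'|\le C\big(\Dc_\alpha(a,Q_L)+\Dc_{\alpha'}(a,Q_L)\big).
\]
By the Markov property, $\Dc_\alpha(a,Q_L)\le8\Dc_\alpha(a,Q_{2L})$. Step 1 with $a=a^\infty$ therefore gives $|\alpha^L-\alpha^{2L}|\le CL^{-c}$. Since $\Dc(a^\infty,Q_L)\to0$ in probability, it also gives $\alpha^L\to\bar a$. So $|\alpha^L-\bar a|\le CL^{-c}$, and the claim follows from Step 1.
\end{proof}

\section{A local limit theorem for the linearized equation}\label{s5}

For $s\le0$ and $n\ge0$, let
\[
G^s(n,x)=\bP^{a^s}_{(n,x)}(X_n=0),\qquad\rho_n^s=\sum_xG^s(n,x),\qquad\Psi(y)=(1+|y|^2)^{-d}.
\]
Thus $G^s$ solves $\Lc_{a^s}G^s=0$ for $n\ge1$, starting from a unit mass at the origin. This equation does not conserve mass, so $\rho^s_n$ is random.

\subsection{An almost optimal upper bound}

\begin{Lemma}\label{upper}
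For $n\ge1$ we have $G^s(n,x)\le K_n\,n^{-d/2}\Psi(x/\sqrt n)$ for all $x$, where $\|K_n\|_p\le C_{p,\delta}\,n^\delta$ for all $p<\infty$ and $\delta>0$.
\end{Lemma}

\begin{proof}
\emph{Step 1: a profile.} As $|y|\to\infty$, we have $\bar P_3\Psi(y)/\Psi(y)\to1$ and $2^{-d}\Psi(y/2)/\Psi(y)\to2^d$. Also $\bar P_3\bar p(1,\cdot)(y)=2^{-d}\bar p(1,y/2)$. Hence, if $\nu=\nu(\delta)>0$ is small, the function $\psi=\bar p(1,\cdot)+\nu\Psi$ satisfies
\begin{equation}\label{profile}
\bar P_3\psi(y)\le2^{\delta-d}\psi(y/2)\qquad(y\in\R^d).
\end{equation}
Define
\[
k_j=\sup_x\frac{2^{jd}G^s(4^j,x)}{\psi(2^{-j}x)},\qquad R_j(x)=\frac{2^d\,\bE^{a^s}_{(4^{j+1},x)}\psi(2^{-j}X_{3\cdot4^j})}{\psi(2^{-j-1}x)}.
\]
Then $k_0\le C$, and $k_{j+1}\le k_j\sup_xR_j(x)$ by the Markov property.

\emph{Step 2: one scale.} We have $\Psi(y+y')\le2^d(1+|y'|^2)^d\Psi(y)$. Together with \eqref{azuma}, this gives $R_j\le C_2$ in every environment, where $C_2=C_2(\delta)$. By dominated convergence it also gives $R_j(x)\le1$ for $|x|\ge M2^j$, in every environment, if $M$ is large.

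For $|x|\le M2^j$, let $Q^j$ be the cylinder of radius $M'2^j$ with axis $x=0$ and bottom time $4^j$. Apply Lemma \ref{twoscale}(ii) in $Q^j$ to $\phi(t,x)=\bar P_{4^{-j}t-1}\psi(2^{-j}x)$. Choose first a large integer $M'$ and then a small $\eps$. By \eqref{profile}, for all large $j$,
\[
\Dc(a^s,Q^j)\le\eps\quad\Longrightarrow\quad\sup_xR_j(x)\le4^\delta.
\]

\emph{Step 3: counting scales.} Apply Proposition \ref{good} with this $\eps$. Let $\beta_j$ be the indicator that the good event of $Q^j$ fails. It depends only on the noise at times in $(4^j,(1+M'^2)4^j]$, so \eqref{count} applies. Choose $\delta'>0$ with $C_2^{2\delta'}\le4^\delta$.

With overwhelming probability at scale $2^J$, we have $\sum_{j<J}\beta_j\le\delta'J$, and $u^s$ is $\eta$-flat in $Q^j$ for all $\delta'J\le j<J$. The second assertion is Proposition \ref{reg}(i). On this event $k_J\le C4^{2\delta J}$. On its complement $k_J\le CC_2^J$. Hence $\|k_J\|_p\le C4^{2\delta J}$. The deterministic bound of Step 2 extends the estimate to all $n\in[4^J,4^{J+1})$.
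\end{proof}

\subsection{Removing the loss}

\begin{Theorem}\label{llt}
There are random variables $\rho^s$ with $\|\rho^s\|_2\le C$ and $\|\rho_n^s-\rho^s\|_2\le Cn^{-c}$. Moreover, for $n\ge1$, the function $\Delta(n,x)=\|G^s(n,x)-\rho^s\bar p(n,x)\|_2$ satisfies
\[
\sup_x\Delta(n,x)\le Cn^{-d/2-c},\qquad\sum_x\Delta(n,x)\le Cn^{-c}.
\]
All constants are uniform in $s\le0$.
\end{Theorem}

\begin{proof}
We drop the superscript $s$. By Proposition \ref{rate}, there is $c_0\in(0,1/4)$ such that $\|\Dc(a^s,Q)^{1/3}\|_4\le CL^{-2c_0}$ for every cylinder $Q$ of radius $L$ whose bottom time is at least $s$. Let $n$ be large, and put
\[
\kappa_1=c_0/24,\qquad r=n^{1/2-\kappa_1},\qquad L=\lceil n^{1/2+\kappa_1}\rceil.
\]

\emph{Step 1: comparison with the heat equation.} Let $S=\sup_xG(\lfloor n/2\rfloor,x)$. Lemma \ref{upper} gives $\|S\|_4\le Cn^{-d/2+\delta}$. For $t\ge n$, define
\[
\phi(t,x)=\sum_yG(n,y)\,\bar p(t-n+r^2,x-y).
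\]
Then $\bar\Lc\phi=0$, $|\phi|\le CS$ and $\|\phi\|_{3,L}\le CS(L/r)^6$. By the maximum principle and Lemma \ref{KT}(ii),
\[
\sup_{x\in\Z^d}|\phi(n,x)-G(n,x)|\le CS\big((r/\sqrt n)^\alpha+r^{-1}\big).
\]
Let $n<n'\le n^{1+\kappa_1}$. We have $G(n',x)=\bE^{a^s}_{(n',x)}G(Z_{n'-n})$. Apply Lemma \ref{twoscale}(ii) in the cylinder of radius $L$ with axis $x$ and bottom time $n$. Since $(L/r)^6\le Cn^{c_0/2}$ and $L^2/n'\ge n^{\kappa_1}$, we obtain for small $\delta$
\[
\|G(n',x)-\phi(n',x)\|_2\le Cn^{-d/2+\delta}\big(n^{-\alpha\kappa_1}+n^{-c_0/2}\big)\le Cn^{-d/2-c_1},\qquad c_1=\alpha\kappa_1/2.
\]

\emph{Step 2: replacing $\phi$ by a multiple of the heat kernel.} Let $\kappa=c_1/d$, and suppose that
\begin{equation}\label{range}
n^{1+\kappa/3}\le n'\le n^{1+\kappa}.
\end{equation}
Then the bound of Step 1 is at most $C(n')^{-d/2-c}$. Furthermore,
\[
|\bar p(n'-n+r^2,x-y)-\bar p(n',x)|\le C(n')^{-d/2}\Big(\frac n{n'}+\Big(\frac{|y|}{\sqrt{n'}}\Big)^{1/2}\Big).
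\]
Since $|y|^{1/2}\Psi(y)$ is integrable, Lemma \ref{upper} gives
\[
|\phi(n',x)-\rho_n\bar p(n',x)|\le CK_n(n')^{-d/2}(n/n')^{1/4}.
\]
Therefore, for some $c>0$ and every small $\delta>0$,
\[
\|G(n',x)-\rho_n\bar p(n',x)\|_2\le C(n')^{-d/2}\min\big\{(n')^{-c},\ (n')^\delta\Psi(x/\sqrt{n'})\big\},
\]
where the second bound comes directly from Lemma \ref{upper}. We use $\min\{a,b\}\le a^{1/4}b^{3/4}$ and the integrability of $\Psi^{3/4}$. This gives
\begin{equation}\label{sum}
\sum_x\|G(n',x)-\rho_n\bar p(n',x)\|_2\le Cn^{-c}.
\end{equation}

\emph{Step 3: convergence of the mass.} We have $\sum_x\bar p(n',x)=1+O((n')^{-1/2})$. So \eqref{sum} gives $\|\rho_{n'}-\rho_n\|_2\le Cn^{-c}$ under \eqref{range}. If $n\le m\le n^{1+\kappa/3}$, then $n'=\lfloor n^{1+\kappa}\rfloor$ satisfies \eqref{range} for both $n$ and $m$. Hence $\|\rho_m-\rho_n\|_2\le Cn^{-c}$.

Summing along a chain of such pairs shows that $\rho_n$ converges in $L^2$ at an algebraic rate. For fixed $n$, $\rho_n$ is bounded by a deterministic constant. So the limit is bounded in $L^2$, uniformly in $s$. Finally, given $n'$, apply Step 2 with $n=\lceil(n')^{1/(1+\kappa)}\rceil$ and replace $\rho_n$ by its limit.
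\end{proof}

\section{Identification and probabilistic interpretation of the limit}\label{s6}

\subsection{The effective constants}

For fixed $n$, $\rho^s_n$ is a polynomial in finitely many values of $a^s$. By \eqref{loceq2}, it converges in $L^2$ as $s\to-\infty$. Since Theorem \ref{llt} is uniform in $s$, the limit
\[
\rho=\lim_{s\to-\infty}\rho^s
\]
exists in $L^2$. Spatial stationarity gives $\E\rho_n^s=\sum_x\E\,\bP^{a^s}_{(n,0)}(X_n=-x)=1$, so $\E\rho=1$. Decomposing $G^s$ according to the last step of the walk and passing to the limit, we find
\begin{equation}\label{inv}
\rho(0,0)=\sum_y\rho(1,y)\,\bP^{a^\infty}_{(1,y)}\big(Z_1=(0,0)\big).
\end{equation}
This says that $\Pi^*\rho=\rho$. Thus $\rho$ spans the annihilator in the proof of Lemma \ref{corr}.

Let $\Nc$ be the number operator, which multiplies the $k$-th Wiener chaos by $k$. The operator $R=(1+\Nc)^{-1}$ is a contraction of $L^2$. It commutes with shifts and preserves expectations. We have obtained the first of the following formulas, and we take the second as the definition of $\bar\sigma$:
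\begin{equation}\label{formulas}
\bar a=\E[\rho\,a^\infty],\qquad\bar\sigma^2=\E[\rho\,R\rho].
\end{equation}
The chaos expansion shows that $\bar\sigma\ge1$, with equality if and only if $\rho=1$ almost surely.

\subsection{Proof of Theorem \ref{main}}

\emph{Step 1: the gradient with respect to the noise.} Assume first that $u_0=0$. Let $T=\lfloor N^2t\rfloor$, and let $\varphi_N(x)$ be the average of $\varphi$ over the cell $N^{-1}(x+[0,1)^d)$. The variable in (i) is
\[
Y_N=N^{-1-d/2}\sum_x\varphi_N(x)\big(u^0(T,x)-\E u^0(T,x)\big).
\]
It is a centred Lipschitz function of finitely many of the $\xi(z)$. At times $n\ge2$ the law of $Hu^0(n,x)$ has a density, so the chain rule applies almost surely. Writing $D_z=\partial/\partial\xi(z)$, we get for $z=(n,y)$ with $1\le n\le T$
\begin{equation}\label{malliavin}
D_zu^0(T,x)=\bP^{a^0}_{(T,x)}(Z_{T-n}=z).
\end{equation}
This is the shift by $z$ of $G^{-n}(T-n,x-y)$. Put
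\[
f_N(z)=\mathbf 1_{\{1\le n\le T\}}\sum_x\varphi_N(x)\,\bar p(T-n,x-y),
\]
where $\bar p(0,\cdot)$ means $\mathbf 1_{\{0\}}$. By Theorem \ref{llt} and Young's convolution inequality,
\begin{equation}\label{grad}
\sum_z\big\|D_zY_N-N^{-1-d/2}f_N(z)\rho(z)\big\|_2^2\le\frac C{N^2}\sum_{n=1}^T\Big((1+T-n)^{-2c}+\|\rho^{-n}-\rho\|_2^2\Big)\longrightarrow0.
\end{equation}
Viewed as a step function of the macroscopic variables, $f_N$ converges in $L^2$ to $f(\tau,y)=\mathbf 1_{(0,t)}(\tau)\bar P_{t-\tau}\varphi(y)$.

If $d=1$ and $\varphi$ is a Dirac mass, then $\varphi_N$ is $N$ times the indicator of a point. We use instead the bound $\sum_x\Delta(k,x)^2\le Ck^{-1/2-2c}$. The right side of \eqref{grad} is then replaced by
\[
\frac CN\sum_{n=1}^T(1+T-n)^{-1/2}\Big((1+T-n)^{-2c}+\|\rho^{-n}-\rho\|_2^2\Big),
\]
which also tends to zero. Again $f_N\to f$ in $L^2$.

\emph{Step 2: the Gaussian limit.} Up to an error that vanishes in $L^2$, the variable $W(g)$ equals $N^{-1-d/2}\sum_zg_N(z)\xi(z)$, where $g_N$ denotes the cell averages of $g$. Let $Y$ be a linear combination of variables of this type and of the type in Step 1. Then
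\[
D_zY=N^{-1-d/2}\big(f_N(z)\rho(z)+g_N(z)\big)+o(1)\quad\text{in }L^2(\P;\ell^2),
\]
with $f_N\to f$ and $g_N\to g$ in $L^2$. By \cite{NP}, every $C^1$ function $\zeta$ with bounded derivative satisfies
\[
\E[Y\zeta(Y)]=\E[\zeta'(Y)\Gamma],\qquad\Gamma=\sum_zD_zY\cdot R\,D_zY.
\]
Since $R$ is a contraction, $\Gamma$ differs by $o(1)$ in $L^1$ from
\[
N^{-d-2}\sum_z\big(f_N\rho+g_N\big)(z)\,\big(f_NR\rho+g_N\big)(z).
\]
The variables $\rho R\rho$, $\rho$ and $R\rho$ are integrable. Approximate the weights in $L^1$ by combinations of indicators of boxes, and apply the mean ergodic theorem. This gives, in $L^1$,
\[
\Gamma\longrightarrow\Sigma^2:=\|f+g\|_{L^2}^2+(\bar\sigma^2-1)\|f\|_{L^2}^2.
\]
Take $\zeta(y)=e^{ivy}$. The characteristic function $\Phi$ of $Y$ satisfies $\Phi'(v)=-v\Sigma^2\Phi(v)+o(1)$, locally uniformly in $v$. Hence $Y$ converges in law to a centred Gaussian variable of variance $\Sigma^2$. This is the law of $W(f+g)+\sqrt{\bar\sigma^2-1}\,W'(f)$, which proves (i) for $u_0=0$.

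\emph{Step 3: the initial condition.} Let $u$ solve \eqref{micro} with $u(0,x)=N^{1-d/2}u_0(x/N)$, and let $b=\lin(Hu^0,Hu)$. By \eqref{diff},
\[
N^{d/2-1}(u-u^0)(T,x)=\bE^b_{(T,x)}u_0(X_T/N).
\]
We also have $|u-u^0|\le N^{1/2}\|u_0\|_\infty$. Let $Q$ be the cylinder of radius $MN$ with axis $x=0$ and bottom time $0$. For every $\eta>0$, the solution $u$ is $\eta$-flat in $Q$ when $N$ is large. Proposition \ref{good} gives $\Dc(b,Q)\to0$ in probability.

Approximate $u_0$ uniformly by smooth functions and apply Lemma \ref{twoscale}(ii). Let $N\to\infty$ and then $M\to\infty$. The right side above converges to $\bar P_tu_0$, locally uniformly and in probability. This completes the proof of (i).

\emph{Step 4: the case of equality.} If $F$ is affine, the environment is constant and $\rho=1$. Conversely, suppose that $\rho=1$. Then \eqref{inv} reads
\begin{equation}\label{null}
\sum_\ell\big[a_\ell^\infty(1,\ell)+a_\ell^\infty(1,-\ell)-2a_\ell^\infty(1,0)\big]=0\quad\text{a.s.}
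\end{equation}
Let $S=\{0\}\cup\Lambda\cup(-\Lambda)$. For $w:S+S\to\R$ and $x\in S$, write $\nabla^2w(x)$ for the vector of second differences of $w$ at $x$. By \eqref{loceq}, $h(1,\cdot)$ is the limit of $\nabla^2u^s(0,\cdot)$. The range of $\nabla^2$ is closed. Hence $h(1,\cdot)=\nabla^2w$ on $S$, where $w$ is the sum of $\xi(0,\cdot)$ and an independent random function. The law of $w$ is equivalent to Lebesgue measure. So \eqref{null} says that the Lipschitz function
\[
J(w)=\sum_{x\in S}F(\nabla^2w(x))
\]
does not depend on $w(0)$. This property is preserved when a linear function is subtracted from $F$.

Let $\ell$ have maximal Euclidean length among the indices of the variables on which $F$ depends. The only term of $J$ that involves both $w(0)$ and $w(2\ell)$ is the term $x=\ell$. In that term both values enter only through the coordinate $q_\ell$. The mixed second difference of $J$ in $w(0)$ and $w(2\ell)$ vanishes, so $F$ is affine in $q_\ell$. Since $F$ is Lipschitz, the coefficient of $q_\ell$ does not depend on the other variables. Subtract this linear term and repeat. After finitely many steps we conclude that $F$ is affine.

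Suppose now that $\bar\sigma>1$ and that a subsequence converges in probability. Its limit is a function of $W$. By (i), $\langle U(t),\varphi\rangle$ would then be a function of $W$. But its conditional variance given $W$ is
\[
(\bar\sigma^2-1)\int_0^t\|\bar P_\tau\varphi\|_{L^2}^2\,d\tau>0.
\]
This contradiction proves (ii).

\emph{Step 5: the variance.} Theorem \ref{llt} gives $\sum_x\|G^s(k,x)\|_2^2\le C(1+k)^{-d/2}$. The upper bound in (iii) follows from \eqref{malliavin} and the Gaussian Poincar\'e inequality. For the lower bound, project on the first chaos:
\[
\Var u^0(n,0)\ge\sum_{k<n}\sum_y\big(\E\,\bP^{a^0}_{(n,0)}(X_k=y)\big)^2.
\]
For each $k$, the inner sum is the squared $\ell^2$ norm of a probability on $\Z^d$ with second moment at most $Ck$. It is therefore at least $c(1+k)^{-d/2}$. \qed

\begin{Remark}
Let $F(q)=\max_{a\in\Ac_0}a\cdot q$, where $\Ac_0\subset\Ac$ is compact and convex. By \eqref{dynkin}, the solution of \eqref{micro} is
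\[
u(n,x)=\max_b\ \bE^b_{(n,x)}\Big[u(0,X_n)+\sum_{k<n}\xi(Z_k)\Big],
\]
where the maximum runs over environments with values in $\Ac_0$. This is the lattice form of the representation of a 2BDSDE as a supremum of linear equations \cite{MPS}. Theorem \ref{main} says that, after recentring, the supremum behaves like the value for the single volatility $\bar a\in\Ac_0$. The optimization also produces the additional noise $W'$, unless $\Ac_0$ is a point.
\end{Remark}

\appendix
\section{Technical results}

\subsection{Proof of Lemma \ref{hess}}

\emph{Step 1: an occupation estimate.} Let $z^*=(2L^2,0)$ and $Q^*=Q_{4L}(z^*)$. Define
\[
\nu(E)=\bE^b_{z^*}\sum_{k<\tau_{Q^*}}\mathbf 1_E(Z_k).
\]
We claim that, for some $N_0$,
\begin{equation}\label{occ}
E\subset Q_L,\quad|E|\ge\eps|Q_L|,\quad L\ge C/\eps\qquad\Longrightarrow\qquad\nu(E)\ge c\,\eps^{N_0}L^2.
\end{equation}

We use dyadic parabolic cubes $I$, of side $r=2^k\ge1$ and height $r^2$. Call $I$ \emph{full} for $E$ if $|I\setminus E|\le\eps_0|I|$. Start the walk on the top face of $I$, at distance less than $\max(1,r/8)$ from a fixed central lattice point. By \eqref{azuma}, it spends expected time at least $cr^2$ in $I$ before leaving it. If $I$ is full, Lemma \ref{KT}(i) bounds the time spent in $I\setminus E$ by $C\eps_0^{1/(d+1)}r^2$. Fix $\eps_0$ so small that the expected time in $E\cap I$ is at least $cr^2$.

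Fix $m$ with $(1+(d+1)/m)(1-\eps_0)\le1-\eps_0/2$. Let $\hat I$ be the union of the translates of the parent of $I$ by $4r^2i$ in time, for $i=d+1,\dots,d+m$. By Lemma \ref{KT}(iii), from any point of $\hat I$ the walk reaches the above part of the top face of $I$ with probability at least $c$, while moving at most $3r$. It spends at most $4mr^2$ steps in $\hat I$. So the strong Markov property gives, for full $I$,
\[
\nu(\hat I)\le C\nu(E\cap I),
\]
provided that the cubes involved, and their spatial $4r$-neighbourhoods, lie in $Q^*$.

Let $E'$ be the union of the sets $\hat I$ over the maximal full cubes $I$. These cubes are disjoint and cover $E$. Hence $\nu(E')\le C\nu(E)$, under the same proviso. Their parents are not full, so the union of the parents has at least $|E|/(1-\eps_0)$ points. Now fix $x$ and consider the sections in time. The section of a parent is contained in a maximal interval of the section of $E'$, extended downwards by a fraction $(d+1)/m$ of its length. It follows that
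\[
|E'|\ge|E|/(1-\eps_0/2).
\]

Iterate, with $E_0=E$ and $E_{j+1}=E_j'$. Put $J=\lceil C\log(2/\eps)\rceil$ and $r_*=cL/J\ge1$. As long as all full cubes have side at most $r_*$, the sets $E_j$ with $j\le J$ stay in $Q_{2L}(L^2,0)$, and the proviso holds. The growth of $|E_j|$ shows that this cannot last for $J$ steps. So, at a first step $j<J$, the set $E_j$ has a full cube of side greater than $r_*$. That cube contains a full cube of side in $(r_*/2,r_*]$. Lemma \ref{KT}(iii) gives $\nu(E_j)\ge c(r_*/L)^Cr_*^2$. Therefore $\nu(E)\ge cC^{-J}J^{-C}L^2$, which is \eqref{occ}.

\emph{Step 2: a change of environment.} Let $\mu=\lambda/(4|\Lambda|)$ and $b'_\ell=b_\ell-\mu\operatorname{sign}(H_\ell v)$. This is an environment with $\lambda/2$ in place of $\lambda$, and
\[
\Lc_{b'}v=\Lc_bv+\mu|Hv|_1.
\]
By \eqref{dynkin}, for every $z\in Q_L$,
\[
\mu\,\bE_z^{b'}\sum_{k<\tau_{Q_L}}|Hv|_1(Z_k)\le3\kappa L^2.
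\]
Let $\eps\in(0,1)$ and assume $L\ge C\eps^{-2}$. Cover all but a fraction $\eps$ of $Q_L$ by disjoint cylinders of radius $r=\lfloor c\eps L\rfloor$, whose enlargements from Step 1 lie in $Q_L$. Suppose that the set $\{|Hv|>M\kappa\}$ has density at least $\eps$ in one of them. Then \eqref{occ} for $b'$ gives $M\eps^{N_0}r^2\le CL^2$.

Consequently, for $M=C\eps^{-N_0-4}$ with $C$ large, this set has density at most $2\eps$ in $Q_L$. If $L<C\eps^{-2}$, the same conclusion follows from $|Hv|\le C\kappa L^2$. This proves the lemma with $\gamma=1/(N_0+4)$. \qed

\subsection{Proof of Lemma \ref{twoscale}}

Normalize $\|\phi\|_{3,L}=1$ and write $\Dc=\Dc(b,Q)$. Taylor's formula gives
\[
\Lc_b\phi=\bar\Lc\phi-L^{-2}\psi\cdot(b-\bar a)+O(L^{-3}),\qquad\psi_\ell=L^2\partial_\ell^2\phi.
\]
By \eqref{dynkin}, it remains to bound $L^{-2}\bE\sum_{k<\sigma}\psi\cdot(b-\bar a)(Z_k)$.

Split time into blocks of length $m=\max(1,\lceil\Dc^{2/3}L^2\rceil)$, and freeze $\psi$ at the start of each block. If $m=1$ this produces no error. Otherwise the total error is at most $C\sqrt m/L\le C\Dc^{1/3}$. By the strong Markov property, the conditional expectation of the sum of $b-\bar a$ over a block, stopped at $\sigma$, is at most $2\Dc L^2$ in norm. So the frozen sums contribute at most $C\Dc(1+L^2/m)\le C\Dc^{1/3}$. This proves (i).

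For (ii), take $\sigma=(n'-n)\wedge\tau_Q$, and bound the probability of $\{\tau_Q<n'-n\}$ by \eqref{azuma}. \qed

\subsection{Proof of Lemma \ref{decay}}

Subtract from $v$ the function that has the same right-hand side in $Q_L$ and vanishes on $\bar Q_L\setminus Q_L$. This function is bounded by $L^2\max|\Lc_bv|$. By the maximum principle, the subtraction does not increase $\Exc(\cdot,L)$. So we may assume $\Lc_bv=0$. After subtracting an affine function and normalizing, we may also assume $|v|\le1$ on $\bar Q_L$.

Consider any sequence of such $v$ with $L\to\infty$ and $\Dc(b,Q_L)\to0$. By Lemma \ref{KT}(ii), a subsequence of the rescaled functions converges uniformly on the half cylinder to a continuous function $v_\infty$. Suppose that $v_\infty-\varphi$ has an interior local maximum at a point where $\bar\Lc\varphi>0$. Apply \eqref{dynkin} to $v$, and Lemma \ref{twoscale}(i) to the rescaled $\varphi$, with $\sigma$ the exit time from a small cylinder whose top is centred at that point. In the limit, the maximum value is strictly smaller than an average of nearby values, which is impossible. The same argument applies to minima.

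Thus $v_\infty$ is a viscosity solution of $\bar\Lc v_\infty=0$, and hence a classical one. Interior estimates show that it is within $C_0\theta^2$ of an affine function of $x$ on the cylinder of radius $2\theta$, where $C_0$ depends only on $d,\Lambda,\lambda$. Choose $\theta$ with $\theta^{-\delta}>2C_0$. If no $\eps$ and $L_0$ had the stated property, we would obtain a sequence contradicting this estimate. \qed

\end{document}
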